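# Skew fractional Brownian motion for all $H<1/2$, and weak uniqueness for fractional SDEs with subcritical drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the skew fractional Brownian motion equation $dX=\lambda\delta_0(X)\,dt+dB^H$ has a pathwise unique strong solution for every $H<1/2$ and $\lambda\in\mathbb R$. Uniqueness, even in law, was known only for $H<1/3$. More generally, we prove uniqueness in law in $\mathbb R^d$ for finite measure drifts when $H<1/(d+1)$, and for $L^q_tL^p_x$ drifts whenever $Hd/p+1/q<1-H$, for all $H\in(0,1)$. In dimension one the solutions are strong and pathwise unique.

## 1. Introduction

Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst index $H\in(0,1)$. Consider
$$dX_t=b_t(X_t)\,dt+dB_t,\qquad X_0=x,\qquad t\in[0,T].\tag{1}$$
For $d=1$ and $b=\lambda\delta_0$, the solution is called *skew fBm*.

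Scaling predicts well-posedness for finite measures when $H<1/(d+1)$, and for $b\in L^q_tL^p_x$ when
$$Hd/p+1/q<1-H.\tag{2}$$
Weak existence in these ranges is due to Butkovsky–Lê–Mytnik [6] and Butkovsky–Gallay [4]. Uniqueness was known only in smaller ranges.

### Previous results

* **Skew fBm.** Strong well-posedness was proved for $H<1/4$ by Catellier–Gubinelli [8], for $H=1/4$ by Anzeletti–Richard–Tanré [2], and for $H<(\sqrt{13}-3)/2$ in [6]. The problem of reaching $H<1/2$ is posed in [6].
* **Measures.** Butkovsky–Mytnik [7] proved weak uniqueness for $b\in B^\alpha_{\infty,\infty}$ with $\alpha>\frac12-\frac1{2H}$ and $H\le\frac12$, and deduced strong results for $d=1$. Their condition covers finite measures for $H<1/(2d+1)$, and hence skew fBm for $H<1/3$.
* **Integrable drifts.** Butkovsky–Lê–Matsuda [5] proved strong existence and path-by-path uniqueness under (2) and further assumptions: $H<1/2$, $p\ge2Hd$, and a restriction when $p\le1/(1-H)$. For $b\in L^1(\mathbb R)$ these again give $H<1/3$.
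* **Bounded drifts.** For $H\le1/2$, weak uniqueness follows from Girsanov's theorem, as in Nualart–Ouknine [15]. The recent preprint [17] reaches $H<(1+\sqrt5)/4$.

### Results

Let $\varphi_\sigma$ be the centred Gaussian density on $\mathbb R^d$ with covariance $\sigma^2I$. For $a\in[0,d]$ and a function or Radon measure $f$, set
$$[f]_a=\sup_{0<\sigma\le1}\sigma^a\sup_y\,(\varphi_\sigma*|f|)(y).$$
This is equivalent to the Morrey norm $\sup_{y,\,r\le1}r^{a-d}|f|(\{|\cdot-y|<r\})$. We have
$$[f]_a\le\|f\|_\infty,\qquad[f]_{d/p}\le C\|f\|_{L^p},\qquad[f]_d\le|f|(\mathbb R^d).$$
Translations and convolutions with probability measures do not increase $[f]_a$.

Our drift is a Borel family $(b_t)$ of $\mathbb R^d$-valued Radon measures satisfying
$$k(t):=[b_t]_a\in L^q(0,T),\qquad Ha+1/q<1-H.\tag{S}$$
Write $\|b\|=\|k\|_{L^q}$ and $b^\delta_t=\varphi_\delta*b_t$ for $0<\delta\le1$, and put
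$$\gamma_*=\min\Big\{1,\ \frac{1-1/q}{H}-1-a\Big\}>0.$$

We use the standard representation $B_t=\int_0^tK(t,v)\,dW_v$, in which $B$ and the Brownian motion $W$ generate the same filtration [14, §5.1].

**Definition.** A *solution* of (1) is a process $X=x+A+B$ on a filtered probability space satisfying the usual conditions, where $W$ is an $(\mathcal F_t)$-Brownian motion, $A$ is continuous, adapted and of finite variation, and
$$A_t=\lim_{\delta\downarrow0}\int_0^tb^\delta_r(X_r)\,dr\quad\text{in probability, for each }t.$$

**Theorem 1.** Let $H\in(0,1)$ and $x\in\mathbb R^d$, and assume (S).

1. A solution exists, and the law of $(X,B)$ is the same for all solutions.
2. If $d=1$, the solution is strong and pathwise unique.
3. If $b$ is a function, the definition agrees with the classical one: $\int_0^T|b_t(X_t)|\,dt<\infty$ and $A=\int_0^\cdot b_t(X_t)\,dt$.
4. Suppose $\sup_n\|b^{(n)}\|<\infty$, $b^{(n)}\to b$ as distributions on $(0,T)\times\mathbb R^d$, and $x_n\to x$. Then the corresponding pairs $(X^{(n)},B)$ converge in law to $(X,B)$.
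5. Let $X^\delta$ solve (1) with drift $b^\delta$. For $0<\gamma<\gamma_*$ and real $V\in C_b^\infty([0,T]\times\mathbb R^d)$,
$$\Big|Ee^{i\int_0^TV_t(X_t)dt}-Ee^{i\int_0^TV_t(X^\delta_t)dt}\Big|\le C(1+\|V\|_\infty)^2\delta^\gamma.\tag{3}$$

**Corollary 2.**

* (a) For all $H<1/2$ and $\lambda\in\mathbb R$, skew fBm exists as a strong solution and is pathwise unique. The same holds for every finite signed measure drift on $\mathbb R$.
* (b) Uniqueness in law holds for every finite vector measure drift on $\mathbb R^d$ if $H<1/(d+1)$.
* (c) Uniqueness in law holds for every $b\in L^q_tL^p_x$ under (2). In particular, it holds for bounded measurable drifts and all $H\in(0,1)$. For $d=1$, these solutions are strong and pathwise unique.

These are the cases $(a,q)=(d,\infty)$ and $a=d/p$ of the theorem.

For finite measures, our definition covers the finite-variation regularized solutions of [6], which by [6] are exactly the solutions of the local-time formulation of (1). Such solutions exist by [6], so Theorem 1 shows that the notions coincide. For $b=\lambda\delta_0$, finite variation is automatic because $A$ is monotone. Sharpness is discussed in Section 6.

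### Method

We start from an idea of Amaba and Ryu [1]. They treat $\Lambda(X_t)$, for a distribution $\Lambda$ and a diffusion $X$, as a generalized Wiener functional. When its norm has an integrable singularity in time, it can be integrated directly. They then combine an Itô formula with elliptic regularity to show that the integral is smoother than the integrand.

We apply this scheme conditionally on the past, using the forward curves of Viens and Zhang [16] as the state. Elliptic regularity is unavailable there; see [3] on the difficulties with the Kolmogorov equation. The obstacle is that the noise on $[s,t]$ need not be able to translate the whole curve after time $t$. Integration by parts therefore leaves derivatives in directions belonging to the later noise, and the gradient estimate does not close.

The new step is to control these derivatives by interpolation. In Cameron–Martin directions, the Kolmogorov solution has derivatives of *every* order bounded independently of the drift. Interpolating these bounds against a little Hölder regularity of the gradient closes the estimate (Lemma 5 and Proposition 6). The drift is never removed by a change of measure.

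**Conventions.** Fix $\gamma\in(0,\gamma_*)$, and put $\beta=H(a+1+\gamma)$ and $\kappa=1-1/q-\beta>0$. Hölder's inequality gives
$$\int_s^t(1+k(r))(r-s)^{-\beta}\,dr\le C(t-s)^\kappa.\tag{4}$$
Unless indicated otherwise, constants depend only on $d,H,T,a,q,\gamma$ and an upper bound for $\|b\|$. We may assume that $k$ is finite everywhere. We write $E_s=E[\,\cdot\,|\mathcal F_s]$, and $|A|_{s,t}$ for the variation of $A$ on $(s,t]$.

## 2. Gaussian estimates

Let $\mathcal C=C([0,T];\mathbb R^d)$, and identify $z\in\mathbb R^d$ with a constant path. For a function $\Psi$ on $\mathcal C$, define
$$S_z\Psi(\theta)=\Psi(\theta+z),\qquad\nabla\Psi(\theta)=\nabla_z\Psi(\theta+z)\big|_{z=0},\qquad\langle\Psi\rangle_\alpha=\sup_{z\ne0}\frac{\|S_z\Psi-\Psi\|_\infty}{|z|^\alpha}.$$
Thus $\nabla$ and $\langle\cdot\rangle_\alpha$ involve only constant directions, and
$$\langle\Psi\rangle_\gamma\le2\|\Psi\|_\infty^{1-\gamma}\|\nabla\Psi\|_\infty^\gamma.\tag{5}$$

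The forward curve of $B$ is
$$M_t(r)=E_tB_r=\int_0^{t\wedge r}K(r,v)\,dW_v.$$
Jensen's inequality and the standard bound $|K(r,v)|\le C(v^{-|H-1/2|}+(r-v)^{-|H-1/2|})$ give
$$E|M_t(r)-M_s(r')|^2\le C\big(|r-r'|^{2H}+|t-s|^{2\min(H,1-H)}\big).$$
So this Gaussian field has a jointly continuous version. We have $M_0=0$ and $M_T=B$, and $M_t-M_s$ is independent of $\mathcal F_s$. Set
$$P_{s,t}\Psi(\theta)=E\Psi(\theta+M_t-M_s),\qquad\text{so that}\qquad P_{s,r}P_{r,t}=P_{s,t}.$$
A function $f$ on $\mathbb R^d$ appearing under $P_{s,t}$ stands for $\theta\mapsto f(\theta(t))$. Finally, let
$$K\eta(r)=\int_0^rK(r,v)\eta_v\,dv,\qquad\sigma(s,t)^2=\int_s^tK(t,v)^2\,dv.$$

**Lemma 3.** For $0\le s<t\le T$ there is a scalar $\eta\in L^2(0,T)$ such that
$$\eta=0\text{ on }[0,s],\qquad K\eta=1\text{ on }[t,T],\qquad\|\eta\|_2\le C(t-s)^{-H}.$$
In particular, $\sigma(s,t)\ge c(t-s)^H$.

*Proof.* Take $d=1$ and put $\ell=t-s$. Fix a smooth $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $h(r)=\chi((r-s)/\ell)$.

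For $\psi=\sum_jc_j1_{[0,r_j]}$, the spectral representation of fBm gives
$$E\Big(\sum c_jB_{r_j}\Big)^2=c_H\int|\hat\psi(\xi)|^2|\xi|^{1-2H}d\xi.$$
By scaling, $\int|\widehat{h'}(\xi)|^2|\xi|^{2H-1}d\xi=C\ell^{-2H}$. Plancherel and Cauchy–Schwarz therefore yield
$$\Big|\sum c_jh(r_j)\Big|=\Big|\int\psi h'\Big|\le C\ell^{-H}\Big\|\sum c_jB_{r_j}\Big\|_{L^2(\Omega)}.$$
By the Riesz theorem, there is a Wiener integral $\zeta=\int_0^T\eta\,dW$ with $\|\eta\|_2\le C\ell^{-H}$ and $h(r)=E[\zeta B_r]=K\eta(r)$.

Since $h=0$ on $[0,s]$, the variable $\zeta$ is independent of $B|_{[0,s]}$, and hence of $W|_{[0,s]}$. Thus $\eta=0$ on $[0,s]$. Finally, $1=K\eta(t)\le\sigma(s,t)\|\eta\|_2$. ∎

Let $\mathcal G_t$ be the space of functions $g=P_{t,T}G$, where $G:\mathcal C\to\mathbb C$ is bounded, Borel, and depends only on the path on $[t,T]$. This space contains the constants and is invariant under $S_z$. Its elements also depend only on the path on $[t,T]$.

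If $\eta\in L^2([0,T];\mathbb R^d)$ vanishes on $[0,t]$, the Cameron–Martin formula gives
$$g(\theta+K\eta)=E\Big[G(\theta+M_T-M_t)\,e^{\int\eta\cdot dW-\|\eta\|_2^2/2}\Big].$$
So $g$ is smooth along finite-dimensional spaces of such directions. Define
$$\|g\|_{t,n}=\max_{0\le j\le n}\ \sup\big\{|\partial^j_{K\eta}g(\theta)|:\ \theta\in\mathcal C,\ \|\eta\|_2\le1,\ \eta=0\text{ on }[0,t]\big\},$$
taking the maximum over components for vector-valued $g$. Derivatives of the exponential are Hermite polynomials, so
$$\|g\|_{t,n}\le\sqrt{n!}\,\|G\|_\infty.\tag{6}$$

**Lemma 4 (smoothing).** Let $f$ be bounded and Borel on $\mathbb R^d$, let $g\in\mathcal G_t$, and let $s<t$. Then $P_{s,t}(fg)$ is smooth in constant directions, and
$$\|\nabla^jP_{s,t}(fg)\|_\infty\le C[f]_a\|g\|_{t,j}\,(t-s)^{-H(a+j)},\qquad j=0,1,2.$$

*Proof.* Take $\eta$ from Lemma 3. Put
$$\eta_1=\eta1_{[s,t]},\qquad h=K(\eta1_{[t,T]}),\qquad\zeta=\int\eta_1\,dW,\qquad N=M_t-M_s,\qquad\ell=t-s.$$
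On $[t,T]$ we have $z=zK\eta_1+zh$, and $h(t)=0$. Applying the Cameron–Martin formula to $N$,
$$P_{s,t}(fg)(\theta+z)=E\Big[f(\theta(t)+N(t))\,g(\theta+N+zh)\,e^{z\cdot\zeta-|z|^2\|\eta_1\|_2^2/2}\Big].$$
This is smooth in $z$, and $z$ no longer appears in $f$. Differentiating at $z=0$ gives
$$|\nabla^jP_{s,t}(fg)(\theta)|\le C\ell^{-jH}\|g\|_{t,j}\,E\big[|f(\theta(t)+N(t))|\,(1+|\ell^H\zeta|^2)\big].$$

Write $N(t)=\sigma\xi$, where $\sigma=\sigma(s,t)$ and $\xi$ is standard Gaussian. The vector $\ell^H\zeta$ is jointly Gaussian with $\xi$ and has variance at most $C$. Hence $E[|\ell^H\zeta|^2\mid\xi]\le C(1+|\xi|^2)$. Since $(1+|y|^2)\varphi_1(y)\le C\varphi_2(y)$, the last expectation is at most
$$C(\varphi_{2\sigma}*|f|)(\theta(t))\le C[f]_a\min(2\sigma,1)^{-a}\le C[f]_a\ell^{-Ha}.\qquad∎$$

We will use the Landau–Kolmogorov inequality for functions on $\mathbb R$:
$$\|R^{(j)}\|_\infty\le C_m\|R\|_\infty^{1-j/m}\|R^{(m)}\|_\infty^{j/m},\qquad0\le j\le m.\tag{7}$$

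**Lemma 5 (mixed derivatives).** Let $u=P_{t,T}U\in\mathcal G_t$ with $|U|\le1$. Suppose that $\nabla u$ exists, has components in $\mathcal G_t$, and satisfies $\langle\nabla u\rangle_\gamma\le\Xi<\infty$. Then for all $n\ge1$ and $\rho\in(0,1]$,
$$\|\nabla u\|_{t,n}\le C_n\big(\rho^{-1}+\rho^{\gamma/2}\Xi\big).$$

*Proof.* Fix $\theta$, a coordinate vector $e$, and a direction $h=K\eta$ allowed in the definition of $\|\cdot\|_{t,n}$. For $\lambda\in\mathbb R$ and $0<r\le1$, set
$$Q_r(\lambda)=\frac{u(\theta+\lambda h+re)-u(\theta+\lambda h)}r,\qquad Q_0(\lambda)=e\cdot\nabla u(\theta+\lambda h).$$
Then $\|Q_r-Q_0\|_\infty\le\Xi r^\gamma$. By (6), $\|Q_r^{(m)}\|_\infty\le2\sqrt{m!}/r$ for every $m$.

Choose $m\ge4n/\gamma$ and apply (7) to $R_r=Q_{r/2}-Q_r$. For $j\le n$,
$$\|R_r^{(j)}\|_\infty\le C_m(\Xi r^\gamma)^{1-j/m}r^{-j/m}\le C_n(1+\Xi)r^{\gamma/2}.$$
Thus the series $Q_0=Q_\rho+\sum_{l\ge0}R_{2^{-l}\rho}$ converges in $C_b^n(\mathbb R)$. Summing the bounds proves the claim. ∎

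## 3. A uniform estimate for the Kolmogorov equation

Fix $\delta\in(0,1]$ and a real $V\in C_b^\infty([0,T]\times\mathbb R^d)$. Each spatial derivative of $b^\delta_t$ is bounded by a $\delta$-dependent multiple of $k(t)$. For $\omega\in\mathcal C$, let $Y^{t,\omega}$ solve
$$Y_r=\omega(r)+\int_t^rb^\delta_v(Y_v)\,dv,\qquad r\in[t,T].$$
Define
$$U_t(\omega)=\exp\Big(i\int_t^TV_r(Y_r^{t,\omega})\,dr\Big),\qquad u_t=P_{t,T}U_t.$$

By ODE theory, $U$, $\nabla U$ and $\nabla^2U$ are jointly continuous in $(t,\omega)$ and bounded, with bounds depending on $\delta$ and $V$. The same holds for $u$. Both $u_t$ and the components of $\nabla u_t=P_{t,T}\nabla U_t$ lie in $\mathcal G_t$. Also,
$$u_0(x)=Ee^{i\int_0^TV_t(X^\delta_t)dt}.$$

If $A$ is a continuous path of finite variation and $X=\omega+A$, then
$$d\big[U_t(\omega+A_t)\big]=\nabla U_t(\omega+A_t)\cdot\big(dA_t-b^\delta_t(X_t)\,dt\big)-iV_t(X_t)U_t(\omega+A_t)\,dt.\tag{8}$$
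Here $\omega+A_t$ is the path $\omega$ shifted by the constant $A_t$.

To verify (8), let $s<t$ and $Y=Y^{s,\omega+A_s}$. The flow property gives
$$U_s(\omega+A_s)=e^{i\int_s^tV_r(Y_r)dr}\,U_t\Big(\omega+A_s+\int_s^tb_r^\delta(Y_r)\,dr\Big).$$
With $\varrho=|A|_{s,t}+\int_s^t(1+k)$, we have $\sup_{[s,t]}|Y-X|=O(\varrho)$. Taylor expansion around $\omega+A_t$ gives the increment form of (8) with error $O(\varrho^2)$. The sum of these errors vanishes as the mesh of a partition tends to zero.

Now take $A=0$ and $\omega=\theta+M_T-M_s$ in (8), integrate over $[s,T]$, and take expectations. Conditioning the integrand at time $t$ on $\mathcal F_t$ gives
$$u_s=1+\int_s^TP_{s,t}\big(b^\delta_t\cdot\nabla u_t+iV_tu_t\big)\,dt.\tag{9}$$

**Proposition 6.** Uniformly in $\delta\in(0,1]$ and $t\in[0,T]$,
$$\langle\nabla u_t\rangle_\gamma+\|\nabla u_t\|_{t,n}\le C_n(1+\|V\|_\infty),\qquad n\ge1,\tag{10}$$
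$$\|S_y\nabla u_t-\nabla u_t\|_{t,1}\le C(1+\|V\|_\infty)|y|^\gamma,\qquad y\in\mathbb R^d.\tag{11}$$

*Proof.* The quantity $\Xi=\sup_t\langle\nabla u_t\rangle_\gamma$ is finite. Lemma 4 and (5) give
$$\langle\nabla P_{s,t}(fg)\rangle_\gamma\le C[f]_a\|g\|_{t,2}(t-s)^{-\beta}.$$
Lemma 4 and (4) allow us to differentiate (9) under the integral. Using (6) for $u_t$, and then Lemma 5 and (4), we obtain
$$\begin{aligned}\Xi&\le C\sup_s\int_s^T\big(k(t)\|\nabla u_t\|_{t,2}+\|V\|_\infty\big)(t-s)^{-\beta}\,dt\\&\le C\big(\rho^{-1}+\rho^{\gamma/2}\Xi+\|V\|_\infty\big).\end{aligned}$$
The constant is independent of $\delta$, $V$ and $\rho$. Choosing $\rho$ with $C\rho^{\gamma/2}\le1/2$ gives $\Xi\le C(1+\|V\|_\infty)$. Lemma 5 now gives (10).

For $|y|\ge1$, (11) follows from (10). For $|y|<1$, choose $\gamma'\in(\gamma,\gamma_*)$ and $m$ with $\gamma'(1-1/m)\ge\gamma$. Estimate (10) also holds for $\gamma'$. Apply (7) to the components of $\lambda\mapsto(S_y\nabla u_t-\nabla u_t)(\theta+\lambda K\eta)$. Their size is at most $C(1+\|V\|_\infty)|y|^{\gamma'}$, and their $m$-th derivatives are at most $C(1+\|V\|_\infty)$. This proves (11). ∎

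## 4. Integrating the drift along perturbations of $B$

In this section $A$ is an adapted càdlàg process of finite variation with $A_0=0$. Jumps will be needed for pathwise uniqueness. Put
$$X=x+A+B,\qquad\Theta_t=x+A_t+M_t\in\mathcal C,\qquad I^\delta_t(A)=\int_0^tb_r^\delta(X_r)\,dr.$$
Note that $\Theta_t(t)=X_t$. As in [6], we use the variation of $A$ as a random control.

**Lemma 7 (Itô inequality).** Assume $E|A|_{0,T}<\infty$. Let $\Psi$ be bounded and Borel with $\langle\Psi\rangle_1<\infty$. Suppose that, for some $L>0$, we have $\langle P_{r,t}\Psi\rangle_1\le L(t-r)^{-\beta}$ for all $r<t$. Then for $s<t$,
$$\big|E_s\Psi(\Theta_t)-P_{s,t}\Psi(\Theta_s)\big|\le L\,E_s\int_{(s,t]}(t-r)^{-\beta}|dA_r|.$$

*Proof.* Let $w_r=P_{r,t}\Psi$ and $\lambda(r)=\min\{\langle\Psi\rangle_1,L(t-r)^{-\beta}\}$. The function $\lambda$ is continuous on $[s,t]$, and $\langle w_r\rangle_1\le\lambda(r)$.

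For $s\le r<r'\le t$, independence gives $E_rw_{r'}(x+A_r+M_{r'})=w_r(\Theta_r)$. Hence
$$\big|E_s[w_{r'}(\Theta_{r'})-w_r(\Theta_r)]\big|\le\lambda(r')E_s|A|_{r,r'}.$$
Sum over a partition and let its mesh tend to zero. ∎

**Lemma 8.** Assume $E|A|_{0,T}<\infty$. For $s<t$ and $\delta\in(0,1]$,
$$E_s\int_s^t|b^\delta_r(X_r)|\,dr\le C(t-s)^\kappa\big(1+E_s|A|_{s,t}\big).\tag{12}$$
Suppose further that $g_r\in\mathcal G_r$ is a jointly measurable family with
$$\langle g_r\rangle_1<\infty,\qquad\|g_r\|_{r,2}\le1,\qquad\|S_yg_r-g_r\|_{r,1}\le|y|^\gamma\quad(y\in\mathbb R^d).$$
Then for $0<\varepsilon<\delta\le1$,
$$\Big|E_s\int_s^tg_r(\Theta_r)\,(b_r^\varepsilon-b_r^\delta)(X_r)\,dr\Big|\le C\delta^\gamma\big(1+E_s|A|_{s,t}\big).\tag{13}$$

*Proof.* Suppose that $(\Psi_r)$ is a measurable family of bounded functions with $\langle\Psi_r\rangle_1<\infty$ and
$$\|P_{v,r}\Psi_r\|_\infty+\|\nabla P_{v,r}\Psi_r\|_\infty\le Lk(r)(r-v)^{-\beta},\qquad v<r.\tag{14}$$
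Lemma 7, Tonelli's theorem and (4) give
$$\Big|E_s\int_s^t\Psi_r(\Theta_r)\,dr\Big|\le CL(t-s)^\kappa\big(1+E_s|A|_{s,t}\big).$$
By Lemma 4, (14) holds for $\Psi_r=|b_r^\delta|$ with $L=C$. This proves (12).

For (13), let $f$ be a component of $b^\varepsilon_r$, and put $g=g_r$ and $w=P_{v,r}(fg)$. Then
$$P_{v,r}\big((S_yf-f)g\big)=(S_yw-w)-P_{v,r}\big((S_yf)(S_yg-g)\big).$$
Apply (5) and Lemma 4 to the first term, and Lemma 4 to the second. For $j=0,1$ this gives
$$\big\|\nabla^jP_{v,r}\big((S_yf-f)g\big)\big\|_\infty\le C|y|^\gamma k(r)(r-v)^{-\beta}.$$
Average over $y\sim N(0,(\delta^2-\varepsilon^2)I)$. The average of $S_yb^\varepsilon_r$ is $b^\delta_r$, so (14) holds for $\Psi_r=(b^\varepsilon_r-b^\delta_r)g_r$ with $L=C\delta^\gamma$. ∎

Call $A$ *$\Lambda$-admissible* if $E_s|A|_{s,T}\le\Lambda$ almost surely for each $s$.

**Lemma 9.** If $A$ is $\Lambda$-admissible, then $I^\delta(A)$ converges uniformly in probability to a continuous process $I(A)$, and
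$$E\Big(\int_s^t|b^\delta_r(X_r)|\,dr\Big)^n\le n!\,\big(C_\Lambda(t-s)^\kappa\big)^n,\tag{15}$$
$$E|I_t(A)-I^\delta_t(A)|^2\le C_\Lambda\delta^\gamma.\tag{16}$$
If $A^n$ and $A$ are $\Lambda$-admissible and $A^n\to A$ uniformly almost surely, then $I_t(A^n)\to I_t(A)$ in $L^2$.

*Proof.* For (15), use Khasminskii's argument: write the power as $n!$ times an integral over ordered times, and apply (12) successively, starting from the last time.

Let $F_r=(b^\varepsilon_r-b^\delta_r)(X_r)$, with $\varepsilon<\delta$. By (13) with $g=1$, followed by (12),
$$E\Big|\int_0^tF_r\,dr\Big|^2=2\int_0^tE\Big[F_s\cdot E_s\int_s^tF_r\,dr\Big]ds\le C_\Lambda\delta^\gamma.$$
So $I_t^\delta(A)$ converges in $L^2$, and (16) holds. By (15) and Kolmogorov's criterion, the family $(I^\delta(A))_\delta$ is tight in $\mathcal C$. The convergence is therefore uniform in probability.

The last assertion follows from (16), since $I_t^\delta$ is a bounded continuous function of the path for fixed $\delta$. ∎

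**Lemma 10.** If $X=x+A+B$ is a solution, then $A$ is $C$-admissible, $A=I(A)$, and $E|A|_{s,t}^n\le C_n(t-s)^{n\kappa}$ for all $n$.

*Proof.* Choose $\delta_j\to0$ such that $I^{\delta_j}_t(A)\to A_t$ almost surely at all rational $t$. Since $A$ is continuous, almost surely
$$|A|_{s,t}\le\liminf_j\int_s^t|b_r^{\delta_j}(X_r)|\,dr\quad\text{for all }s<t.\tag{17}$$

Let $A'$ be $A$ stopped when its variation reaches $R$. Then (17) also holds with $A'$ and $x+A'+B$ in place of $A$ and $X$. Conditional Fatou and (12) give
$$E_s|A'|_{s,t}\le C(t-s)^\kappa\big(1+E_s|A'|_{s,t}\big).$$
The left side is finite, so it is at most $1$ whenever $C(t-s)^\kappa\le1/2$. Let $R\to\infty$ and sum over finitely many intervals to get admissibility. Then $A=I(A)$ by the definition of a solution. The moment bound follows from (15), (17) and Fatou's lemma. ∎

## 5. Proof of Theorem 1

### Uniqueness in law and the rate (3)

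Let $X=x+A+B$ be any solution. Take $U$ and $u$ from Section 3, and put $Z_t=\exp(i\int_0^tV_r(X_r)\,dr)$. By (8) with $\omega=x+B$,
$$Z_T-U_0(x+B)=\int_0^TZ_t\nabla U_t(x+B+A_t)\cdot\big(dA_t-b_t^\delta(X_t)\,dt\big).$$

We have $E_t\nabla U_t(x+B+A_t)=\nabla u_t(\Theta_t)$. The two processes in this identity are bounded and continuous, and the integrator is adapted with integrable variation. Taking expectations in right-endpoint Riemann sums therefore gives
$$EZ_T-u_0(x)=E\int_0^TZ_t\nabla u_t(\Theta_t)\cdot\big(dA_t-b_t^\delta(X_t)\,dt\big).$$

By Lemmas 9 and 10, $I_t^\varepsilon(A)\to A_t$ in $L^2$ for each $t$, and the total variations are bounded in $L^2$. Approximating the bounded continuous integrand by step processes, we get
$$EZ_T-u_0(x)=\lim_{\varepsilon\downarrow0}E\int_0^TZ_tF^\varepsilon_t\,dt,\qquad F^\varepsilon_t=\nabla u_t(\Theta_t)\cdot(b_t^\varepsilon-b_t^\delta)(X_t).$$

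By Proposition 6, (13) applies to each component of $\nabla u$ after division by $C(1+\|V\|_\infty)$. Since $A$ is admissible,
$$\Big|E_s\int_s^TF_t^\varepsilon\,dt\Big|\le C(1+\|V\|_\infty)\delta^\gamma.$$
Moreover, $|\dot Z_s|\le\|V\|_\infty$ and
$$E\int_0^TZ_tF_t^\varepsilon\,dt=E\int_0^TF_t^\varepsilon\,dt+\int_0^TE\Big[\dot Z_s\,E_s\int_s^TF_t^\varepsilon\,dt\Big]ds.$$
This proves (3).

Letting $\delta\to0$ shows that $E\exp(i\int_0^TV_t(X_t)dt)$ is the same for all solutions. By linearity in $V$, so are the joint laws of the variables $\int_0^TV_t(X_t)dt$. Countably many of these continuous functionals separate the points of $\mathcal C$, so they generate its Borel $\sigma$-field. Hence the law of $X$ is unique. Finally, $B=X-x-\lim_\delta\int_0^\cdot b_r^\delta(X_r)dr$, so the law of $(X,B)$ is unique.

### Existence and stability

Let $b^{(n)}$ and $x_n$ be as in part 4, and suppose that $X^{(n)}=x_n+A^{(n)}+B$ are corresponding solutions. For existence, take $b^{(n)}=b^{1/n}$ and $x_n=x$, for which ODE theory supplies solutions.

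By Lemma 10, the triples $(A^{(n)},W,B)$ are tight. Let $(A,W,B)$ be a subsequential limit in law. Independence of the future increments of $W$ from the past passes to the limit. Thus $W$ is Brownian in the augmented joint filtration. The law of $(W,B)$ is unchanged, so $B=\int K\,dW$. By lower semicontinuity, $A$ has finite variation. Put $X=x+A+B$.

Fix $\delta$. For all $s<t$ and $y\in\mathbb R^d$,
$$\int_s^t(\varphi_\delta*b^{(n)}_r)(y)\,dr\longrightarrow\int_s^tb^\delta_r(y)\,dr.$$
Indeed, since $q>1$ and $\sup_n\|b^{(n)}\|<\infty$, the test function $1_{[s,t]}\varphi_\delta(y-\cdot)$ can be replaced by a smooth compactly supported one with an error that is small uniformly in $n$.

The Lipschitz constants of $\varphi_\delta*b_r^{(n)}$ are bounded in $L^1(dr)$, uniformly in $n$. Approximating paths by step functions, we deduce that
$$\int_0^t(\varphi_\delta*b^{(n)}_r)(\omega^n_r)\,dr\longrightarrow\int_0^tb_r^\delta(\omega_r)\,dr\quad\text{whenever }\omega^n\to\omega\text{ in }\mathcal C.$$

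Apply (16) to each $X^{(n)}$. Skorokhod's representation and Fatou's lemma give
$$E\Big|A_t-\int_0^tb_r^\delta(X_r)\,dr\Big|^2\le C\delta^\gamma.$$
So $X$ is a solution. Together with uniqueness in law, this proves parts 1 and 4.

### Strong existence and pathwise uniqueness for $d=1$

Following the idea of Le Gall [13], we show that the maximum of two solutions is a solution. This requires care, because a measure drift can charge the set of times at which they coincide.

Let $X^j=x+A^j+B$, $j=1,2$, be solutions on the same filtered space. By Lemma 10, both $A^j$ are $\Lambda$-admissible for some $\Lambda$. Put $D=A^1-A^2$. For $\varepsilon\in(0,1]$, set $\tau'_0=0$ and
$$\tau_n=\inf\{t\ge\tau'_{n-1}:D_t=\varepsilon\},\qquad\tau_n'=\inf\{t\ge\tau_n:D_t=0\},$$
with $\inf\emptyset=\infty$. Define
$$J_\varepsilon=[0,T]\cap\bigcup_n[\tau_n,\tau_n'),\qquad\tilde A^\varepsilon=A^2+D1_{J_\varepsilon}.$$

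By continuity of $D$, the set $J_\varepsilon$ is a finite union of intervals. The process $\tilde A^\varepsilon$ is adapted and càdlàg. We have $D>0$ on $J_\varepsilon$ and $D<\varepsilon$ off it. Hence
$$\|\tilde A^\varepsilon-A^1\vee A^2\|_\infty\le\varepsilon,\qquad1_{J_\varepsilon}\to1_{\{D>0\}}\quad\text{pointwise}.$$

The jumps of $\tilde A^\varepsilon$ occur at the times $\tau_n$ and have size $\varepsilon$. Each jump in $(s,T]$, except possibly the first, is preceded by its own rise of $D$ from $0$ to $\varepsilon$ within $(s,T]\setminus J_\varepsilon$. Therefore
$$|\tilde A^\varepsilon|_{s,T}\le|A^2|_{s,T}+|D|_{s,T}+\varepsilon.$$
Thus all the $\tilde A^\varepsilon$, and also $A^1\vee A^2=A^2+D^+$, are $(3\Lambda+1)$-admissible.

The process $x+\tilde A^\varepsilon+B$ equals $X^1$ on $J_\varepsilon$ and $X^2$ off it. There are finitely many intervals, and $I^\delta(A^j)\to A^j$ uniformly in probability. Consequently
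$$I_t(\tilde A^\varepsilon)=A_t^2+\int_0^t1_{J_\varepsilon}\,dD.$$
Let $\varepsilon\to0$, using the last assertion of Lemma 9 on the left and dominated convergence on the right. Since $D$ is continuous, has finite variation and starts at $0$,
$$I_t(A^1\vee A^2)=A_t^2+\int_0^t1_{\{D>0\}}\,dD=A^2_t+D_t^+=A^1_t\vee A^2_t.$$
So $X^1\vee X^2$ is a solution. It dominates each $X^j$ and, by part 1, has the same law. Hence $X^1=X^2$ almost surely.

Now apply the Yamada–Watanabe construction [12, §5.3.D]. It puts two copies of a solution, conditionally independent given $W$, on one filtered space on which $W$ is Brownian. The copies coincide, so $X=\Gamma(W)$ for a Borel map $\Gamma$.

Since $(X_t,W|_{[0,t]})$ is independent of the later increments of $W$, the process $X$ is adapted to the completed filtration of $W$. This is also the filtration of $B$. By part 1, $\Gamma$ is the same for all solutions, up to null sets. This proves part 2.

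### Function-valued drifts

For part 3, it suffices to show that for every continuous adapted $A$ of finite variation with $A_0=0$,
$$\int_0^T|b_t^\delta-b_t|(X_t)\,dt\to0\quad\text{in probability}.\tag{18}$$
By stopping, assume that $|A|_{0,T}$ is bounded. Put
$$\epsilon(s,t)=E\int_{(s,t]}(t-r)^{-\beta}|dA_r|.$$
By (4), $\int_0^T(1+k(t))\epsilon(0,t)\,dt<\infty$. So for almost every $t$, we have $\epsilon(0,t)<\infty$ and $\epsilon(s,t)\to0$ as $s\uparrow t$. Fix such a $t>0$.

For bounded Lipschitz $f$, Lemmas 4 and 7 give
$$\big|Ef(X_t)-E(\varphi_{\sigma(s,t)}*f)(\Theta_s(t))\big|\le C[f]_a\,\epsilon(s,t).$$
Since $[f]_a\le\|f\|_\infty$, the law of $X_t$ is a total-variation limit of absolutely continuous laws. It is therefore absolutely continuous. Mollification and Fatou's lemma now show that for every Borel $f\ge0$ with $[f]_a<\infty$,
$$Ef(X_t)\le E(\varphi_{\sigma(s,t)}*f)(\Theta_s(t))+C[f]_a\,\epsilon(s,t).\tag{19}$$

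Take $f_\delta=|b_t^\delta-b_t|$. Then $[f_\delta]_a\le2k(t)$ and $f_\delta\to0$ in $L^1_{\rm loc}$. For fixed $s$, it follows that $\varphi_{\sigma(s,t)}*f_\delta\to0$ pointwise and boundedly. Letting $\delta\to0$ and then $s\uparrow t$ in (19) gives $Ef_\delta(X_t)\to0$.

With $s=0$, (19) bounds this expectation by $Ck(t)(t^{-Ha}+\epsilon(0,t))$, which is integrable in $t$. Dominated convergence proves (18), and completes the proof of Theorem 1. ∎

## 6. Sharpness

**Condition (2) is sharp up to equality.** The following is a variant of the counterexamples of Galeati–Gerencsér [9]. Suppose $Hd/p+1/q>1-H$, and choose $\nu\in(0,H)$ with $\nu(1+d/p)+1/q>1$. Take $\chi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ equal to $\pm e_1$ on $\{|y\mp e_1|\le1/2\}$, and set
$$b_t(y)=\nu t^{\nu-1}\chi(t^{-\nu}y).$$
Then $\|b_t\|_{L^p}=Ct^{\nu-1+\nu d/p}$, so $b\in L^q_tL^p_x$.

Since $t^{-\nu}B_t\to0$ as $t\downarrow0$, both $X^\pm_t=\pm t^\nu e_1+B_t$ solve (1) from $x=0$ up to a positive stopping time. They extend to $[0,T]$, because $b$ is uniformly Lipschitz in space away from $t=0$. Their laws differ, since $t^{-\nu}X^\pm_t\to\pm e_1$.

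**Corollary 2(a) fails at $H=1/2$.** There the local-time equation has no solution for $|\lambda|>1$, by Harrison–Shepp [10].

**Part 2 of Theorem 1 needs $d=1$.** For $d=2$ and each $H>1/2$, Hess-Childs and Rowan [11] construct bounded time-dependent drifts for which pathwise uniqueness fails. By Theorem 1, these equations nevertheless have a unique law.
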